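\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcounter{num}
\newenvironment{theo}{\refstepcounter{num}\bigskip\noindent{\bf Theorem~\arabic{num}. }\it}{\par\medskip}
\newenvironment{cor}{\refstepcounter{num}\bigskip\noindent{\bf Corollary~\arabic{num}. }\it}{\par\medskip}
\newenvironment{lemma}{\refstepcounter{num}\bigskip\noindent{\bf Lemma~\arabic{num}. }\it}{\par\medskip}
\newenvironment{prop}{\refstepcounter{num}\bigskip\noindent{\bf Proposition~\arabic{num}. }\it}{\par\medskip}
\newenvironment{proof}{\medskip\noindent{\it Proof. }}{$\Box$\bigskip}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
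\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\LA}{\langle}
\newcommand{\RA}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Kac's theorem for symmetric and mixed representations of quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A symmetric representation of a quiver is a system of linear mappings and bilinear forms on vector spaces, some of which may be orthogonal or symplectic. For every symmetric quiver and every algebraically closed field of characteristic different from two, the dimension vectors of indecomposable symmetric representations are determined. They are the positive roots of a folded root system. Over finite fields these representations are counted by polynomials that are independent of the orientation and invariant under the Weyl group. These polynomials can have negative coefficients, but an analogue of Kac's positivity conjecture is proved for representations that have no torus of isometries.
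\end{abstract}

\section{Introduction}

Gabriel~\cite{Gabriel} proved that the indecomposable representations of a Dynkin quiver correspond to its positive roots. Kac~\cite{Kac80,Kac83} removed the restriction on the graph. For every quiver the dimension vectors of indecomposable representations are the positive roots of a root system, and a real root carries exactly one indecomposable. Moreover, the number of absolutely indecomposable representations over $\FF_q$ is a polynomial in $q$, which is independent of the orientation and invariant under the Weyl group. Kac conjectured that its coefficients are non-negative. This was proved in~\cite{CBVdB} for indivisible dimension vectors and in~\cite{HLV} in general.

Many problems of linear algebra involve bilinear forms as well as linear mappings. They lead to the {\it mixed} representations of~\cite{Zubkov,LZ}, where the dual of a vertex space can be assigned to another vertex. They also lead to the more general representations of {\it symmetric} quivers~\cite{DW} and {\it signed} quivers~\cite{Shmelkin}, where a vertex can be orthogonal or symplectic and a form can be required to be symmetric or skew-symmetric. Generators of invariants and semi-invariants were found by Zubkov~\cite{Zubkov}, by Lopatin and Zubkov~\cite{LZ}, and by Lopatin~\cite{Lopatin}. Invariants distinguish only closed orbits. To account for all orbits one needs the indecomposable representations.

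An indecomposable symmetric representation is either indecomposable as an ordinary representation or the sum of such a representation and its dual \cite{QSS,Sergeichuk,DW}. This does not say which dimensions occur, since one must know which ordinary indecomposables admit a form of the required sign. Derksen and Weyman~\cite{DW} classified the symmetric quivers of finite and tame type. Shmelkin~\cite{Shmelkin} described the dimensions by root systems for signed quivers of these types, and gave a sufficient condition for such a description to hold. Hubery~\cite{Hubery} extended Kac's theorem to quivers with an automorphism, where no forms arise. As far as we know, the problem for general wild symmetric quivers has remained open. Two obstacles are that the usual reflection functors do not apply at a vertex carrying a form, and that no generic stability condition is compatible with the duality.

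The present paper solves this problem in characteristic different from two. As an example, consider subspaces of dimensions $u_1,u_2,u_3$ in an orthogonal space of dimension $n>0$. Their classification is a wild problem. Our result implies that an indecomposable triple exists if and only if
$$n^2+2(u_1^2+u_2^2+u_3^2)-2n(u_1+u_2+u_3)\leq 2,$$
and that it is unique when the left hand side is positive.

Section~\ref{s_prel} contains the definitions and the known results that we use.

In Section~\ref{s_series} we prove that indecomposable symmetric representations are counted by polynomials that do not depend on the orientation (Theorem~\ref{t_poly}). The method is an extension of Hua's formula~\cite{Hua}.

In Section~\ref{s_red} we show that these polynomials are invariant under the Weyl group (Theorem~\ref{t_weyl}). The missing reflection functors are replaced by a comparison of flags in the radical of a form.

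The main results are stated in Section~\ref{s_main}. Theorem~\ref{t_main} says that the dimensions of indecomposable symmetric representations are exactly the positive roots. For mixed representations these are the roots of the underlying graph, no matter which edges carry mappings and which carry forms. Theorem~\ref{t_pos} is the analogue of Kac's positivity conjecture. The first theorem is proved in Section~\ref{s_proof} along Kac's plan. The second is proved in Section~\ref{s_pos} by adapting the method of~\cite{CBVdB,HLV}. The idea of counting objects whose automorphism group contains no torus comes from the work of Jakob and Yun on principal bundles~\cite{JY}.

Section~\ref{s_ex} treats the example above and shows that the literal analogue of Kac's conjecture is false.

We obtain a closed formula for the number of parameters only under a restriction on the signs. In general this number is the degree of a polynomial that can be computed from the formulas of Section~\ref{s_series}.

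\section{Preliminaries}\label{s_prel}

\subsection{Notations and remarks}

Let $K$ be an algebraically closed field of characteristic different from $2$. The letter $q$ denotes a power of an odd prime $p$. We write $\FF$ for an algebraic closure of $\FF_q$ and $F$ for the Frobenius map over $\FF_q$.

A quiver $\cQ=(\cQ_0,\cQ_1)$ is finite and may have loops and multiple arrows. An arrow $a$ has head $a'$ and tail $a''$. The lattice $\ZZ^{\cQ_0}$ has the standard basis $\ee_i$ and the form
$$(\al,\be)=2\sum_{i\in\cQ_0}\al_i\be_i-\sum_{a\in\cQ_1}(\al_{a'}\be_{a''}+\al_{a''}\be_{a'}).$$
If there is no loop at $i$, put $\rho_i(\al)=\al-(\al,\ee_i)\ee_i$. Every counting function below is zero on vectors that have a negative or non-integral coordinate.

By Rosenlicht's theorem, a constructible union of orbits splits into finitely many pieces that have geometric quotients. The largest dimension of these quotients is its {\it number of parameters}.

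\begin{theo}\label{t_kac} {\rm(Kac \cite{Kac80,Kac83})}
An indecomposable representation of $\cQ$ over $K$ of dimension $\be$ exists if and only if $\be$ is a positive root of $\cQ$. The number of parameters is then $1-\frac12(\be,\be)$. The number $A_\be(q)$ of absolutely indecomposable representations over $\FF_q$ is a polynomial in $q$ independent of the orientation. If $\be$ is not a multiple of $\ee_i$, then $A_{\rho_i\be}=A_\be$.
\end{theo}

Every non-zero $\be\geq0$ with connected support and $(\be,\ee_i)\leq0$ for all $i$ is a root. For a Euclidean graph every $\be$ with $(\be,\be)=2$ is a root. The next lemma is also due to Kac.

\begin{lemma}\label{l_ineq}
Let $\al\geq0$ have connected support, and assume that $(\al,\ee_i)\leq0$ for all $i$ and $(\al,\al)<0$. If $\al=\be+\ga$ with non-zero $\be,\ga\geq0$, then $(\be,\ga)<0$.
\end{lemma}
\begin{proof}
Restrict $\cQ$ to the support of $\al$ and put $x_i=\be_i/\al_i$. Then
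$$(\be,\ga)=\sum_i\al_ix_i(1-x_i)(\al,\ee_i)-\sum_a\al_{a'}\al_{a''}(x_{a'}-x_{a''})^2\leq0.$$
Equality forces $x_i$ to be a constant strictly between $0$ and $1$, and then $(\al,\al)=0$.
\end{proof}

\subsection{The space of symmetric representations}

\noindent{\bf Definition 1.} A {\it symmetric quiver} is a quiver with an involution $\si$ of its vertices and arrows such that $(\si a)'=\si(a'')$, and with a sign $\ep=\pm1$ on each fixed vertex and each fixed arrow. We put $\ep=1$ on all other vertices and arrows. A fixed vertex is called {\it orthogonal} or {\it symplectic}, and a fixed arrow {\it symmetric} or {\it skew}, according as its sign is $1$ or $-1$.

A {\it symmetric representation} is a representation $M=(M_i,M_a)$ with perfect pairings between $M_i$ and $M_{\si i}$ such that
\begin{equation}\label{e_sym}
\LA x,y\RA=\ep(i)\LA y,x\RA,\qquad \LA M_ax,y\RA=\ep(a)\LA M_{\si a}y,x\RA .
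\end{equation}
Here $x\in M_i$, $y\in M_{\si i}$ in the first equation, and $x\in M_{a''}$, $y\in M_{\si a'}$ in the second. We denote by $\Aut M$ the group of isometries of $M$. A non-zero symmetric representation is {\it indecomposable} if it is not an orthogonal sum of two non-zero ones.
\bigskip

Thus a pair of arrows $a\neq\si a$ carries one arbitrary linear mapping, and a fixed arrow carries a symmetric or skew form on $M_{a''}$. To {\it change the orientation} means to reverse the arrows in some $\si$-orbits, keeping their signs.

Let $\Lambda$ be the lattice of $\si$-invariant vectors, and let $L\subseteq\Lambda$ consist of those that are even at all symplectic vertices. The index $+$ denotes the vectors with non-negative coordinates. For $\al\in L_+$ fix spaces $M_i$ of dimensions $\al_i$ and their pairings. The collections $(M_a)$ satisfying~\eqref{e_sym} form a vector space $\cR_\al$. The isometry group $\cG_\al$ of the spaces acts on it, and is a product of general linear, orthogonal and symplectic groups. We have
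$$d(\al):=\dim\cR_\al-\dim\cG_\al=\tfrac12\tau(\al)-\tfrac14(\al,\al),$$
where
$$\tau(\al)=\sum_{\si i=i}\ep(i)\al_i+\sum_{\si a=a}\ep(a)\al_{a'}.$$

For an ordinary representation $X$ define its dual by $(DX)_i=X_{\si i}^*$ and $(DX)_a=\ep(a)\ep(a'')X_{\si a}^*$. Then $D^2X\simeq X$, and pairings~\eqref{e_sym} give an isomorphism $M\simeq DM$. Let $\cN$ be the set of isomorphism classes of ordinary indecomposable representations. Let $\cN^+\subseteq\cN$ consist of those that admit pairings~\eqref{e_sym}.

\begin{lemma}\label{l_str} {\rm(\cite{QSS,Sergeichuk,DW,Shmelkin})} Over $K$ the following statements hold.

1. Isomorphic symmetric representations are isometric.

2. The indecomposable symmetric representations are the $X\in\cN^+$ and the sums $X\oplus DX$ with $X\in\cN\setminus\cN^+$.

3. Let $M\simeq\bigoplus X^{m_X}$ be symmetric. The group $\Aut M$ is smooth, and its quotient by the unipotent radical is a product over the $D$-orbits in $\cN$. The factor is $O(m_X)$ if $X\in\cN^+$, it is $Sp(m_X)$ if $X\simeq DX$ and $X\notin\cN^+$, and it is $GL(m_X)$ otherwise.
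\end{lemma}

Part~3 expresses the fact that $\Aut M$ is the unitary group of the algebra $\End M$ with its adjoint involution. Since $2$ is invertible, this group maps onto the unitary group of the semisimple quotient of $\End M$, with connected unipotent kernel.

We call $M$ {\it distinguished} if $\Aut M$ contains no non-trivial torus. By part~3 this means that $M$ is a sum of pairwise non-isomorphic members of $\cN^+$.

\subsection{Roots}

For a $\si$-orbit $I$ of vertices put $\al_I=\sum_{i\in I}\ee_i$, except that $\al_I=2\ee_i$ for a symplectic vertex. These vectors form a basis of $L$, and $(\al_I,\al_J)\leq0$ for $I\neq J$. We call $I$ {\it real} if $(\al_I,\al_I)>0$. A real orbit has no loops and is of one of five types. The last column lists the dimensions of the indecomposable symmetric representations supported on $I$.
$$\begin{array}{cll}
{\rm(a)}&\text{two vertices, not joined}&\al_I\\
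{\rm(b)}&\text{an orthogonal vertex}&\al_I\\
{\rm(c)}&\text{a symplectic vertex}&\al_I\\
{\rm(d)}&\text{two vertices joined by one symmetric arrow}&\al_I,\ \al_I\\
{\rm(e)}&\text{two vertices joined by one skew arrow}&\al_I,\ 2\al_I
\end{array}$$
For real $I$ let $w_I$ be $\rho_i\rho_{\si i}$ in type (a), $\rho_i$ in types (b) and (c), and $\rho_i\rho_{\si i}\rho_i$ in types (d) and (e). It commutes with $\si$, preserves $L$, and acts on $\Lambda$ as the reflection in $\al_I$. Let $W$ be the group generated by all $w_I$.

The {\it fundamental set} $\Sigma$ consists of the non-zero $\al\in L_+$ such that $(\al,\al_I)\leq0$ for all $I$ and the support of $\al$ is connected in the quotient graph $\cQ/\si$.
\bigskip

\noindent{\bf Definition 2.} The {\it real roots} of the symmetric quiver are the elements of $W\al_I$ for real $I$, together with the elements of $2W\al_I$ for $I$ of type (e). The {\it imaginary roots} are the elements of $W\Sigma$. A root is {\it positive} if it lies in $L_+$.
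\bigskip

If all orbits are real, then the numbers $2(\al_I,\al_J)/(\al_I,\al_I)$ form a symmetrizable generalized Cartan matrix. Apart from the doubles coming from type (e), our positive roots are then those of the corresponding Kac--Moody algebra \cite[Theorem 5.4]{KacBook}.

\section{Definition and properties of the series $P$}\label{s_series}

In this section $K=\FF$. The maps $F$ and $D$ commute on $\cN$ and preserve $\cN^+$.
\bigskip

\noindent{\bf Definition 3.} Among objects of dimension $\al$, let
\begin{itemize}
\item $E_\al(q)$ count the $F$-fixed classes of indecomposable symmetric representations;
\item $S_\al(q)$ count the $F$-fixed elements of $\cN^+$;
\item $C_\al(q)$ count the $F$-fixed classes of distinguished representations;
\item $B_\al(q)$ count the $X\in\cN$ with $FX\simeq DX$.
\end{itemize}

Thus $E_\al(q)$ counts absolutely indecomposable symmetric representations over $\FF_q$, up to isometry over $\FF$. The number of $F$-stable $D$-orbits in a set is the average of the numbers of fixed points of $F$ and of $FD$. Hence Lemma~\ref{l_str} gives
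\begin{equation}\label{e_E}
E_\al=S_\al-S_{\al/2}+\frac12B_{\al/2}+\frac12\sum_{\be+\si\be=\al}A_\be .
\end{equation}
The series $C=\sum C_\al z^\al$ is the product of the factors $1+z^{c\be}$ over the $F$-orbits in $\cN^+$, where $c$ is the length of an orbit and $\be$ is the dimension of its members. Therefore
\begin{equation}\label{e_C}
\log C=\sum_{r\geq1}\sum_\al\frac{S_\al(q^r)}{r}\,(z^{r\al}-z^{2r\al}).
\end{equation}

For a finite group $H$ let $u(H)$ be the proportion of its elements whose order is a power of $p$. This proportion does not change on passing to the quotient by a normal $p$-subgroup. Put
$$P=\sum_\al P_\al z^\al=\sum_Mu(\Aut M)\,z^{\dim M},$$
where $M$ runs over the $\FF_q$-isometry classes of symmetric representations over $\FF_q$. All forms at the orthogonal vertices are allowed.

Define $P'$ in the same way for {\it Hermitian} representations. These are representations over $\FF_{q^2}$ with sesquilinear pairings that satisfy~\eqref{e_sym} with conjugated right hand sides. For $\al\in\Lambda_+$ they are the rational points of an $\FF_q$-form of the ordinary representation space, whose Frobenius map acts on isomorphism classes as $FD$.

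\begin{lemma}\label{l_prod} We have
\begin{align}
\log P&=\log C+\sum_{r\geq1}\frac1{2r}\Big(\sum_\be\frac{A_\be(q^r)}{q^r-1}z^{r(\be+\si\be)}+\sum_\al\frac{B_\al(q^r)}{q^r+1}z^{2r\al}\Big),\label{e_P}\\
\log P'&=\sum_{r\ \rm odd}\sum_\al\frac{B_\al(q^r)}{r(q^r+1)}z^{r\al}+\sum_{r\ \rm even}\sum_\be\frac{A_\be(q^r)}{r(q^r-1)}z^{r(\be+\si\be)/2}.\label{e_Pp}
\end{align}
\end{lemma}
\begin{proof}
A connected group of dimension $n$ and rank $l$ has $q^{n-l}$ unipotent rational points~\cite{Steinberg}. Together with Euler's product expansion this gives
\begin{align*}
\log\sum_mu(GL_m(q))t^m&=\sum_r\frac{t^r}{r(q^r-1)},\\
\log\sum_mu(U_m(q))t^m&=\sum_r\frac{t^r}{r(q^r-(-1)^r)},\\
\log\sum_mu(Sp_{2m}(q))t^m&=\sum_r\frac{t^r}{2r}\Big(\frac1{q^r-1}+\frac1{q^r+1}\Big).
\end{align*}
Moreover, the sum of $u(O(V))$ over the orthogonal spaces $V$ of dimension $2m$ equals $u(Sp_{2m}(q))$, and so does the sum for dimension $2m+1$.

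By Lang's theorem and Lemma~\ref{l_str}, the series $P$ is a product over the orbits of $\LA F,D\RA$ in $\cN$. Let $X$ belong to such an orbit and have dimension $\be$. Let $c$ be the least positive integer with $F^cX\in\{X,DX\}$, and put $t=z^{c(\be+\si\be)}$. The factor of the orbit is one of the three series above, with $q^c$ in place of $q$. It is the first if $F^cX=X\neq DX$, the second if $F^cX=DX\neq X$, and the third if $X=DX$. If $X\in\cN^+$, there is the additional factor $1+z^{c\be}$.

The additional factors multiply to $C$. In each of the three cases the logarithm of the main factor is
$$\sum_r\frac{z^{r(\be+\si\be)}}{2r}\Big(\frac{\#\{Y:F^rY=Y\}}{q^r-1}+\frac{\#\{Y:F^rY=DY\}}{q^r+1}\Big),$$
where $Y$ runs over the orbit. This proves~\eqref{e_P}.

Automorphism groups of ordinary representations are connected. So Hermitian representations correspond bijectively to $FD$-fixed isomorphism classes, and $P'$ is a product over the $FD$-orbits in $\cN$. An orbit of length $c$ contributes the groups $U_m(q^c)$ if $c$ is odd and $GL_m(q^c)$ if $c$ is even. This gives~\eqref{e_Pp}.
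\end{proof}

Put $\varphi_m(x)=\prod_{1\leq j\leq m}(1-x^{-j})$. For an orbit $I$ of vertices define
$$\begin{array}{lll}
b_I(m)=\varphi_m(q),&b'_I(m)=\varphi_m(q^2)&\text{ if }\#I=2,\\
b_I(m)=\varphi_{\lfloor m/2\rfloor}(q^2),&b'_I(m)=\varphi_m(-q)&\text{ if }\#I=1.
\end{array}$$

\begin{lemma}\label{l_hua} We have
\begin{align*}
P_\al&=\sum\ \prod_{k\geq1}\frac{q^{\frac12(-1)^{k-1}\tau(\al^k)-\frac14(\al^k,\al^k)}}{\prod_Ib_I(m^k_I)},&
P'_\al&=\sum\ \prod_{k\geq1}\frac{q^{-\frac12(\al^k,\al^k)}}{\prod_Ib'_I(m^k_I)}.
\end{align*}
The sums run over the sequences $\al^1\geq\al^2\geq\ldots$ in $\Lambda_+$ with sum $\al$, and $m^k=\al^k-\al^{k+1}$. In the first sum $m^k_i$ must be even whenever $i$ is fixed and $\ep(i)=(-1)^k$.
\end{lemma}
\begin{proof}
The Cayley transform identifies unipotent isometries with nilpotent skew-adjoint endomorphisms. Hence $P_\al=\sum\#\cR^e/\#Z(e)$. Here the sum runs over the isometry classes of collections of spaces with pairings and a nilpotent skew-adjoint endomorphism $e$. The space $\cR^e$ consists of the representations commuting with $e$, and $Z(e)$ is the centralizer of $e$ in the isometry group.

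Let $e$ have $m^k_i$ Jordan blocks of size $k$ at the vertex $i$. By~\cite[IV]{SS}, the class of $e$ is determined by these numbers and by non-degenerate forms of dimension $m^k_i$ and sign $(-1)^{k-1}\ep(i)$ at the fixed vertices. The reductive part of $Z(e)$ is the product of the isometry groups of these forms and of the groups $GL(m^k_I)$ for $\#I=2$. Summing over the forms, we get
$$\sum1/\#Z(e)=q^{-\dim Z(e)}\prod_{k,I}b_I(m^k_I)^{-1}.$$

The mappings $M_i\to M_j$ commuting with $e$ form a space of dimension $\sum_k\al^k_i\al^k_j$. On one Jordan block of size $n$ the spaces of $e$-invariant symmetric and skew forms have dimensions $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$. Therefore the $e$-invariant forms of sign $\ep$ on $M_i$ form a space of dimension
$$\tfrac12\sum_k\big((\al^k_i)^2+\ep(-1)^{k-1}\al^k_i\big).$$
At a fixed vertex $i$ the Lie algebra of isometries is the space of forms of sign $-\ep(i)$. So $\dim\cR^e-\dim Z(e)$ is the stated exponent.

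In the Hermitian case there is one class for each Jordan type. The dimensions of $\cR^e$ and $Z(e)$ are those for ordinary representations, and the reductive factors are $GL_m(q^2)$ and $U_m(q)$.
\end{proof}

\begin{theo}\label{t_poly}
For odd $q$ the functions $E_\al,S_\al,C_\al$ are polynomials in $q$ with integer coefficients. They do not depend on the orientation or on the characteristic. The degrees of $E_\al$ and $S_\al$ are the numbers of parameters of the representations that they count.
\end{theo}
\begin{proof}
By Lemma~\ref{l_hua}, $P_\al$ and $P'_\al$ are rational functions of $q$ independent of the orientation. By Theorem~\ref{t_kac} the same holds for $A_\be$. Induction on $\al$ gives this property successively for $B$ by~\eqref{e_Pp}, for $C$ by~\eqref{e_P}, for $S$ by~\eqref{e_C}, and for $E$ by~\eqref{e_E}. A rational function with integer values at infinitely many integers is a polynomial.

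Each of $E_\al,S_\al,C_\al$ counts the $F$-stable orbits in a constructible subset of $\cR_\al$ defined over $\FF_p$. By Rosenlicht's theorem it counts the points of a variety. The rationality of the zeta function shows that the coefficients are integers, and the Lang--Weil estimate gives the degree.
\end{proof}

\section{Reduction to the fundamental set}\label{s_red}

Let $U$ be a space of dimension $u$ over $\FF_q$ or $\FF_{q^2}$. Fix one kind of form: symmetric, skew, Hermitian or skew-Hermitian. Consider triples $(V,b,f)$, where $b$ is a possibly degenerate form of this kind on $V$ and $f:U\to V$ is linear. Put $J=f(U)$, and call the triple {\it reduced} if $J^\perp\subseteq J$.

A triple is reduced if and only if there is no orthogonal decomposition $V=V'\oplus V''$ with $V'\neq0$ and $J\subseteq V''$. Indeed, such a $V'$ lies in $J^\perp$ and not in $J$. Conversely, suppose that $J^\perp\not\subseteq J$. If $V^\perp\not\subseteq J$, then a line of $V^\perp$ splits off. Otherwise $J^{\perp\perp}=J$, so $b$ is non-zero on $J^\perp$, and a non-degenerate subspace of $J^\perp$ splits off.

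Let $\cU_n$ be the set of reduced triples with $\dim V=n$, up to isometries of $V$ compatible with $f$. Let $\cU^0_n$ be the subset where $b$ is non-degenerate. The group $GL(U)$ acts on both sets.

\begin{lemma}\label{l_flag}
The automorphism group of a reduced triple is a $p$-group. Every $g\in GL(U)$ has equally many fixed points in $\cU_n$ and in $\cU_{2u-n}$. The same holds for $\cU^0_n$ and $\cU^0_{2u-n}$.
\end{lemma}
\begin{proof}
Let $R$ be the radical of the form $f^*b$ on $U$. Put $K_1=\ker f$ and $K_2=f^{-1}(V^\perp)$, so that $K_1\subseteq K_2\subseteq R$. For a reduced triple $J^\perp=f(R)$, and $b$ pairs $V/J$ perfectly with $R/K_2$. An automorphism therefore acts trivially on $J$ and on $V/J$, which proves the first claim. We also obtain
\begin{equation}\label{e_n}
n=u-\dim K_1+\dim R/K_2 .
\end{equation}

Write $J=J_0\oplus R_0\oplus V^\perp$ with $R_0\oplus V^\perp=J^\perp$. Then $J_0$ is non-degenerate. The space $V$ is obtained from $J$ by adjoining a totally isotropic space that is orthogonal to $J_0$ and dual to $R_0$. Hence a reduced triple is determined by $(f^*b,K_1,K_2)$, and all such data occur. The form $b$ is non-degenerate exactly when $K_1=K_2$.

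Fix a $g$-invariant form on $U$ with radical $R$. The restriction of $g$ to $R$ is conjugate to its transpose. So it fixes as many flags $K_1\subseteq K_2\subseteq R$ with successive quotients of dimensions $(n_1,n_2,n_3)$ as with dimensions $(n_3,n_2,n_1)$. By~\eqref{e_n} this exchange replaces $n$ by $2u-n$. It preserves the condition $n_2=0$.
\end{proof}

\begin{theo}\label{t_weyl}
Let $I$ be a real orbit, and let $\al\in L_+$ not be a multiple of $\al_I$. Then $E_{w_I\al}=E_\al$ and $S_{w_I\al}=S_\al$.
\end{theo}
\begin{proof}
By the proof of Lemma~\ref{l_prod} we have $P=P^IP^{\rm red}$. Here $P^I$ is the sum over representations supported on $I$, and $P^{\rm red}$ is the sum over those with no non-zero summand supported on $I$. We claim that $P^{\rm red}_\al=P^{\rm red}_{w_I\al}$, and likewise for $P'$. The argument is the same for both series.

Choose $i\in I$. By Lemma~\ref{l_hua} we may change the orientation. In types (a), (d) and (e) make every arrow between $i$ and a vertex outside $I$ end at $i$. In types (d) and (e) also make the fixed arrow start at $i$. In types (b) and (c) exactly one arrow of each pair $a,\si a$ at $i$ ends at $i$.

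A representation now consists of its restriction $Y$ to $\cQ_0\setminus I$, the space $V=M_i$, and a mapping
$$f:U=\bigoplus_{a'=i}Y_{a''}\longrightarrow V.$$
In types (b) and (c) the space $V$ also carries a non-degenerate form, and in types (d) and (e) a possibly degenerate one. Put $n=\dim V$ and $u=\dim U$. The reflection $w_I$ replaces $n$ by $u-n$ in type (a) and by $2u-n$ in the other types. It does not change the dimension of $Y$.

There is no summand supported on $I$ exactly when $f$ is surjective in type (a), and when the triple is reduced in the other types. So, for a given $Y$, these data are classified by a $GL(U)$-set $\cU(n)$. It is the set of $n$-dimensional quotients of $U$ in type (a), the set $\cU^0_n$ in types (b) and (c), and the set $\cU_n$ in types (d) and (e).

The group $\Aut M$ maps onto the stabilizer in $\Aut Y$ of the corresponding point of $\cU(n)$. By Lemma~\ref{l_flag} the kernel is a $p$-group. Consequently
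$$P^{\rm red}_\al=\sum_Y\frac1{\#\Aut Y}\sum_g\#\,\cU(n)^g,$$
where $g$ runs over the unipotent elements of $\Aut Y$. In types (b)--(e) the claim follows from Lemma~\ref{l_flag}. In type (a) it follows because $g$ fixes equally many subspaces of dimensions $n$ and $u-n$.

Thus $P^{\rm red}$ is a $w_I$-invariant series supported on the monoid $\Lambda_+\cap w_I\Lambda_+$, and so is its logarithm. It follows that the coefficients of $\log P$ and $\log P'$ are $w_I$-invariant on vectors not supported on $I$.

On such vectors $A_\be$ is $w_I$-invariant by Theorem~\ref{t_kac}. Induction on the greatest common divisor of the coordinates gives the invariance of $B$ from~\eqref{e_Pp}. The same induction then gives the invariance of $S$ from~\eqref{e_C} and~\eqref{e_P}. Finally, apply~\eqref{e_E}.
\end{proof}

\section{Indecomposable symmetric representations}\label{s_main}

\subsection{Formulation of the Theorems}

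\begin{theo}\label{t_main}
Let $\cQ$ be any symmetric quiver, and let $K$ be an algebraically closed field of characteristic different from $2$.

1. An indecomposable symmetric representation of dimension $\al$ exists if and only if $\al$ is a positive root in the sense of Definition~2.

2. Let $\al$ be a positive real root. If $\al\in W\al_I$ with $I$ of type {\rm(d)}, there are exactly two such representations up to isometry. Otherwise there is exactly one.

3. Suppose that $\cQ$ has no symplectic vertices and no skew arrows. Let $\al\in W\al_0$, where $\al_0\in\Sigma$ has connected support in $\cQ$ and $(\al_0,\al_0)<0$. Then $S_\al$ is monic of degree $d(\al_0)$, and the indecomposable symmetric representations of dimension $\al$ depend on exactly $d(\al_0)$ parameters.
\end{theo}

\begin{theo}\label{t_pos}
For every symmetric quiver and every $\al\in L_+$, the polynomial $C_\al(q)$ has non-negative coefficients.
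\end{theo}

\subsection{Particular case of mixed representations}

Let $\Gamma$ be a finite graph. Assign a space $V_i$ to each vertex, and write $V_i^+=V_i$ and $V_i^-=V_i^*$. To each edge between $i$ and $j$ assign a bilinear form on $V_i^{\pm}\times V_j^{\pm}$, where the two signs are prescribed for that edge. A linear mapping is a form with opposite signs. These systems are the mixed representations of~\cite{Zubkov,LZ}, and $\Gamma$ is obtained by identifying dual vertices.

\begin{cor}
For any choice of signs, the dimensions of indecomposable mixed representations over $K$ are exactly the positive roots of $\Gamma$. For a real root the indecomposable representation is unique.
\end{cor}
\begin{proof}
Take two vertices $i^+,i^-$ for each vertex of $\Gamma$, and two arrows for each edge, carrying the form and its transpose. This gives a symmetric quiver on which $\si$ acts freely. The form on $L$ is twice the form of $\Gamma$. The real orbits correspond to the vertices without loops and are all of type (a). So Definition~2 gives the roots of $\Gamma$, and Theorem~\ref{t_main} applies.
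\end{proof}

\section{Proof of Theorem~\ref{t_main}}\label{s_proof}

For fixed $\cQ$ and $\al$ the assertions about existence, number of classes and number of parameters are first-order statements about $K$. By the Lefschetz principle we may take $K=\FF$. Then indecomposables exist if and only if $E_\al\neq0$. If $E_\al$ is constant, it equals the number of their classes.

\begin{lemma}\label{l_eucl}
Let the graph of $\cQ$ be Euclidean, possibly a single loop, with minimal imaginary root $\de$. If $n>0$ and $n\de\in L$, then $E_{n\de}\neq0$.
\end{lemma}
\begin{proof}
By Theorem~\ref{t_poly} we may choose the orientation. Since $\si$ reverses every fixed arrow, it has only isolated fixed points on the graph. On a tree it therefore has exactly one fixed point, which excludes the types $\tilde E$. Three cases remain.

{\it Case 1. The graph is $\tilde D_m$, with leaves $i,j$ at one end and $\si i,\si j$ at the other.} Direct all arrows from the first end to the second. Let $\be$ be the indicator vector of the path from $i$ to $\si j$. Then $\be+\si\be=\de$. The root $\be+k\de$ is not $\si$-invariant, so Lemma~\ref{l_str} gives an indecomposable $X\oplus DX$ of dimension $(2k+1)\de$.

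For $n=2k$ define $X$ as follows. Put $K^k$ at the leaves and $X_i\oplus X_j$ at the inner vertices, with the obvious inclusions and identity mappings. Let the mappings to $\si i$ and $\si j$ be $(1\ \,1)$ and $(N\ \,1)$, where $N$ is a nilpotent Jordan block. Then $\End X=K[N]$, so $X$ is indecomposable. The path from $j$ to $\si i$ is invertible in $X$ and singular in $DX$. Hence $X\not\simeq DX$, and $X\oplus DX$ is as required.

{\it Case 2. The graph is a cycle and $\si$ is a half-turn.} For odd $n$ argue as in Case~1, with $\be$ the indicator vector of one half of the cycle. For $n=2k$ let $X$ have $K^k$ at all vertices, $N$ on one arrow $a$, and identity mappings on the others. It is indecomposable, and $X\not\simeq DX$ because $\si a\neq a$.

{\it Case 3. The graph is a cycle and $\si$ is a reflection.} There are two fixed points, each a vertex or the middle of an arrow. Let their signs be $\ep_1,\ep_2$. Choose one half of the cycle and let the fixed arrows start in it. Put $K^n$ at its vertices and identity mappings on its non-fixed arrows. It remains to find an orthogonally indecomposable pair of forms $b_1,b_2$ of signs $\ep_1,\ep_2$ on $K^n$, where a form at a fixed vertex must be non-degenerate. If $n$ is odd, there are no symplectic vertices.

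If $\ep_1=\ep_2=1$, take $b_1$ non-degenerate and $b_1^{-1}b_2$ a self-adjoint Jordan block with eigenvalue $1$.

If $n$ is odd and the signs differ, say $\ep_1=1$, take $b_1$ non-degenerate and $b_1^{-1}b_2$ a regular nilpotent element of $\mathfrak{so}_n$.

If $n$ is odd and both signs are $-1$, both fixed points lie on arrows. Then we argue as in Case~2.

Finally, let $n=2k$ and $(\ep_1,\ep_2)\neq(1,1)$. Put
$$b_1=\begin{pmatrix}0&1\\ \ep_1&0\end{pmatrix},\qquad b_2=\begin{pmatrix}0&1+N\\ \ep_2(1+N)^T&0\end{pmatrix}.$$
The operator $b_1^{-1}b_2$ has two Jordan blocks, with eigenvalues $1$ and $\ep_1\ep_2$. On a proper orthogonal summand it would be a single block. If $\ep_1\neq\ep_2$ this is impossible, because the spectrum on any summand is stable under change of sign. If both signs are $-1$ it is impossible, because the skew form $b_2-b_1$ cannot have a one-dimensional radical on a space of even dimension.
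\end{proof}

\begin{prop}\label{p_fund}
If $\al\in\Sigma$, then $E_\al\neq0$.
\end{prop}
\begin{proof}
We may assume that $\al$ is non-zero at all vertices. Since $(\al,\ee_i)=(\al,\ee_{\si i})$, we have $(\al,\ee_i)\leq0$ for all $i$.

If $\cQ$ is not connected, it has two components exchanged by $\si$. The restriction of $\al$ to one of them is a root of $\cQ$. An indecomposable $X$ of that dimension gives the required $X\oplus DX$.

Let $\cQ$ be connected. If $(\al,\al)=0$, then $(\al,\ee_i)=0$ for all $i$. So $\cQ$ is Euclidean, and Lemma~\ref{l_eucl} applies.

Let $(\al,\al)<0$. The decomposable representations in $\cR_\al$ form the finite union of the sets $\cG_\al\cdot(\cR_\be\times\cR_\ga)$, where $\be+\ga=\al$ and $\be,\ga\in L_+$ are non-zero. Such a set has dimension at most $\dim\cG_\al+d(\be)+d(\ga)$. Its codimension is thus at least
$$d(\al)-d(\be)-d(\ga)=-\tfrac12(\be,\ga),$$
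which is positive by Lemma~\ref{l_ineq}. So a general element of $\cR_\al$ is indecomposable.
\end{proof}

We now prove parts 1 and 2. Define $\tilde E$ on $L\setminus\{0\}$ by $\tilde E_{\pm\al}=E_\al$ for $\al\in L_+$, and by zero on vectors with coordinates of both signs. By Theorem~\ref{t_weyl} this function is $W$-invariant. The table in Section~\ref{s_prel} gives its values on real roots, which proves part~2. By Proposition~\ref{p_fund} it is non-zero on imaginary roots.

Conversely, let $E_\al\neq0$. Replace $\al$ by an element of $W\al\cap L_+$ with the least sum of coordinates. If $\al$ is a multiple of $\al_I$ for a real $I$, then it is a real root by the table. Otherwise $w_I\al\in L_+$ for every real $I$, and minimality gives $(\al,\al_I)\leq0$. For non-real $I$ this inequality is automatic. The support of an indecomposable is connected in $\cQ/\si$, so $\al\in\Sigma$. This proves part~1.

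For part~3 we may assume that $\al=\al_0$, by Theorem~\ref{t_weyl}. The function $\tau$ is non-negative on $\Lambda_+$. If $\al=\be+\si\be$, then Lemma~\ref{l_ineq} shows that the integer
$$d(\al)+\tfrac12(\be,\be)=\tfrac12\big(\tau(\al)-(\be,\si\be)\big)$$
is positive. This integer is a lower bound for the codimension in $\cR_\al$ of the set of sums $X\oplus DX$ with $\dim X=\be$. So a general element of $\cR_\al$ lies in $\cN^+$, and $\deg S_\al\geq d(\al)$. By Theorem~\ref{t_kac} the indecomposables $X\oplus DX$ depend on at most $1-\frac12(\be,\be)\leq d(\al)$ parameters.

For a sequence in Lemma~\ref{l_hua} with $\al^1\neq\al$, Lemma~\ref{l_ineq} gives
$$(\al,\al)-\sum_k(\al^k,\al^k)=\sum_k(\al^k,\al-\al^k)<0.$$
Also $\sum_k(-1)^{k-1}\tau(\al^k)\leq\tau(\al)$. Hence $P_\al\sim q^{d(\al)}$ as $q\to\infty$. Since $S_\al(q)\leq C_\al(q)\leq P_\al(q)$ and $S_\al$ has integer coefficients, it is monic of degree $d(\al)$. This completes the proof of Theorem~\ref{t_main}.

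\section{Proof of Theorem~\ref{t_pos}}\label{s_pos}

Fix $\al$. By Theorem~\ref{t_poly} we may take $p$ and $q$ as large as we wish. Choose split pairings over $\FF_q$, and write $\cG=\cG_\al$, $\cR=\cR_\al$, $d=d(\al)$. Let $\cT\subseteq\cB$ be a split maximal torus and a Borel subgroup of the identity component $\cG^\circ$. Denote the Lie algebras by $\fg,\ft,\fb$, and put $\nu=\dim\cG^\circ/\cB$.

Put $\Omega=N_\cG(\cT)/\cT$ and $\Omega^\circ=N_{\cG^\circ}(\cT)/\cT$, and choose representatives defined over $\FF_p$. Let $\sgn$ be the character of $\Omega$ given by the parity of the number of positive roots of $\cG^\circ$ that are made negative. Identify $\fg$ with its dual by the trace form on $\bigoplus M_i$. The moment map $\mu:\cR\times\cR^*\to\fg$ is defined by $\tr(\mu(x,y)\phi)=y(\phi\cdot x)$.

Call a non-zero cocharacter of $\cT$ {\it small} if its standard coordinates lie in $\{0,1,-1\}$. Call $\xi\in\ft$ {\it generic} if $\tr(\xi\,d\lambda)\neq0$ for all small $\lambda$. The centralizer of a generic element in $\cG^\circ$ is $\cT$. By conjugation these notions apply to every maximal torus.

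We will use the following observation. Let $\cH$ be the unitary group of a subalgebra of $\prod\End M_i$ that is closed under adjoints. By the Cayley transform $\cH$ is smooth, and its Lie algebra consists of the skew-adjoint elements of the subalgebra. Let $s\in\Lie\cH$ be semisimple, with spectral projections $\pi_c$. Then each $\pi_c-\pi_{-c}$ with $c\neq0$ is the differential of a small cocharacter of $\cH$. In particular, if $\cH$ contains a non-trivial torus, it has a small cocharacter. This applies to the stabilizer of a point of $\cR$. It also applies to the stabilizer of a point of $\cR\times\cR^*$ and an isotropic flag, since $\cR^*$ is the space of symmetric representations of the opposite quiver.

For $w\in\Omega$ and a generic $\xi\in\ft(\FF)$ fixed by $wF$, put
$$N(w,\xi)=\#\mu^{-1}(\xi)^{wF}\big/\#\cT^{wF}.$$

\begin{lemma}\label{l_pure}
There are a dense open set $\ft^\circ\subseteq\ft$ of generic elements and a finite-dimensional graded space $\bigoplus H^j$ over $\overline{\mathbb Q}_l$, with commuting actions of $\Omega$ and $F$, having the following properties. The eigenvalues of $F$ on $H^j$ have absolute value $q^{j/2}$, and
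$$N(w,\xi)=q^{2d+2\nu}\sum_j(-1)^j\tr\big((wF)^{-1},H^j\big)$$
for all $\xi\in\ft^\circ$ fixed by $wF$. This formula remains true when $q,F$ are replaced by $q^n,F^n$.
\end{lemma}
\begin{proof}
Put $Z=\cG^\circ\times^{\cB}\mu^{-1}(\fb)$. It is a closed subscheme of $\cR\times\cR^*\times\cG^\circ/\cB$. The projection $\fb\to\ft$ gives an invariant map $f:Z\to\ft$. Choose a character $\theta$ of $\cT$ that defines an ample line bundle on $\cG^\circ/\cB$ and is non-zero on all small cocharacters. Let $Z^{ss}$ be the corresponding semistable locus.

A cocharacter fixing a semistable point pairs to zero with $\theta$. By the observation above, the stabilizers on $Z^{ss}$ contain no non-trivial torus. Closed orbits in $Z^{ss}$ have reductive stabilizers, which are therefore finite. So all orbits in $Z^{ss}$ are closed and have finite stabilizers. These stabilizers are smooth, so their Lie algebras vanish. Thus the moment map for $\cB$ is smooth at the points in question, and $f$ is smooth on $Z^{ss}$.

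We obtain a smooth Deligne--Mumford stack $\cX=[Z^{ss}/\cG^\circ]$ with a smooth map $f$ to $\ft$. Denote its fibres by $\cX_\xi$. Its coarse space has the same $l$-adic cohomology and is projective over the affine cone $(\cR\times\cR^*)/\!/\cG^\circ$.

Scalar multiplication on $\cR\times\cR^*$ contracts this cone to its vertex, and $f$ has weight $2$ for this action. Let $\mathcal C$ be the fibre of $\cX$ over the vertex. It is proper and stable under scalars, so its points lie in $\cX_0$. By the contraction lemma~\cite{Springer84} and proper base change, the restrictions from $\cX$ and from $\cX_0$ to $\mathcal C$ are isomorphisms in cohomology. Put $H^j=H^j(\cX)$. Its weights are at least $j$ because $\cX$ is smooth, and at most $j$ because $\mathcal C$ is proper~\cite{Deligne}. So $H^j$ is pure of weight $j$.

We claim that the restriction $H^*(\cX)\to H^*(\cX_\xi)$ is an isomorphism for every $\xi$. Let $\cX'$ be the pullback of $\cX$ along the map $\mathbb A^1\to\ft$, $t\mapsto t^2\xi$. It is smooth over $\mathbb A^1$. The contraction argument gives $H^*(\cX)=H^*(\cX')=H^*(\cX_0)$, and the scalar action identifies $\cX'\setminus\cX_0$ with $\cX_\xi\times\mathbb G_m$. The normal bundle of $\cX_0$ in $\cX'$ is trivial, so the Gysin map is zero. The Gysin sequence then shows that the natural map
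$$H^*(\cX')\otimes H^*(\mathbb G_m)\to H^*(\cX'\setminus\cX_0)=H^*(\cX_\xi)\otimes H^*(\mathbb G_m)$$
is an isomorphism of $H^*(\mathbb G_m)$-modules. Reducing modulo $H^1(\mathbb G_m)$ proves the claim.

Let $\xi$ be generic. Then $f^{-1}(\xi)=\cG^\circ\times^{\cT}\mu^{-1}(\xi)$. No point of it is fixed by a non-trivial torus, because a small cocharacter fixing $(x,y)$ is orthogonal to $\mu(x,y)$. Since $f^{-1}(\xi)$ is closed in $Z$, no non-trivial cocharacter has a limit at any of its points. By the Hilbert--Mumford criterion all these points are stable. Hence over generic elements $\cX$ is the quotient of the preimage under $\mu$ by $\cT$, and $\Omega$ acts on this quotient. The fibres have dimension $2d+2\nu$, if they are non-empty.

By generic base change there is an $\Omega$-stable dense open set $\ft^\circ$ of generic elements on which the stalks of $R^jf_*\overline{\mathbb Q}_l$ are the spaces $H^j(\cX_\xi)$. By the claim this sheaf is constant on $\ft^\circ$ with fibre $H^j$. Its $\Omega$-equivariant structure gives an action of $\Omega$ on $H^j$ commuting with $F$. The stated formula is the trace formula for $wF$ on $\cX_\xi$, combined with Poincar\'e duality.
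\end{proof}

\begin{lemma}\label{l_count}
Let $p$ and $q$ be large. For each $w\in\Omega$ choose a generic $\xi_w$ fixed by $wF$. Then
$$\frac1{\#\Omega}\sum_{w\in\Omega}\sgn(w)N(w,\xi_w)=q^{d+\nu}C_\al(q).$$
\end{lemma}
\begin{proof}
The cosets of $\Omega^\circ$ in $\Omega$ correspond to the isometry classes of collections of spaces with pairings over $\FF_q$. Fix a coset and use the corresponding forms of $\cG$ and $\cR$. As $w$ runs over the coset, we get the usual parametrization of the rational maximal tori $\cT_w$ of $\cG^\circ$, and $\xi_w$ becomes a rational element of $\Lie\cT_w$. Below, all elements, subspaces and tori are rational, and $\#$ counts rational points.

Let $\psi$ be a non-trivial additive character of $\FF_q$. Write $\phi=s+e$ for the Jordan decomposition of $\phi\in\fg$, and let $\cL$ be the connected centralizer of $s$. The formula of Springer and Kazhdan \cite{Springer76,Kazhdan} (see also \cite[7.3]{Letellier}) says that the sum of $\psi(\tr\eta\phi)$ over the $\cG^\circ(\FF_q)$-conjugates $\eta$ of $\xi_w$ equals $\sgn(w)q^\nu R_w(\phi)$, where
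$$R_w(\phi)=\frac1{\#\cL}\sum_gQ^{\cL}_{g\cT_wg^{-1}}(e)\,\psi\big(\tr(s\,g\xi_wg^{-1})\big).$$
Here $Q$ denotes the Green function, and $g\in\cG^\circ$ runs over the elements with $s\in\Lie(g\cT_wg^{-1})$.

Let $\fh_x$ be the Lie algebra of the stabilizer $\cH_x$ of $x\in\cR$. By orthogonality of characters, the number of $y$ with $\mu(x,y)=\eta$ is $q^d\sum_{\phi\in\fh_x}\psi(\tr\eta\phi)$. Therefore
\begin{equation}\label{e_N}
\sgn(w)N(w,\xi_w)=\frac{q^{d+\nu}}{\#\cG^\circ}\sum_{x\in\cR}\ \sum_{\phi\in\fh_x}R_w(\phi).
\end{equation}
We claim that the average of the inner sum over the coset is $\#\fh_x$ if $x$ is distinguished, and zero otherwise.

For semisimple $s$ let $\fa(s)$ be the span of $s,s^3,s^5,\ldots$. Over $\FF$ it is spanned by the elements $\pi_c-\pi_{-c}$. So it has the same centralizer as $s$, and it lies in $\fh_x$ or in the Lie algebra of a maximal torus of $\cG^\circ$ or $\cH_x$ whenever $s$ does. Below $\fa$ and $\fa'$ denote subspaces of this form. Suppose that $\fa$ and a generic $\xi$ lie in the Lie algebra of one maximal torus, and put
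$$\kappa(\fa)=\sum_{\fa(s)=\fa}\psi(\tr s\xi).$$
If $\fa\neq0$, then $s\mapsto\tr s\xi$ is a non-zero linear function on $\fa$, and hence $\sum_{\fa'\subseteq\fa}\kappa(\fa')=0$. Since $\kappa(0)=1$, induction shows that $\kappa(\fa)$ does not depend on $\xi$ or on the torus.

In the inner sum of~\eqref{e_N} collect the terms with the same $\fa(s)$ and $e$. The values of $\psi$ add up to $\kappa(\fa)$. The average over $w$ of the remaining factor is
$$\sum_{\cT'\subseteq\cL}\frac{\#\cT'}{\#\cL}\,Q^{\cL}_{\cT'}(e)=1,$$
where $\cT'$ runs over the maximal tori of $\cL$. This is the expression of the trivial character as the average of the Deligne--Lusztig characters $R_{\cT'}(1)$, see~\cite[7.14]{DL}. So the average in the claim equals
\begin{equation}\label{e_av}
\sum_{\fa\subseteq\fh_x}\kappa(\fa)\cdot\#\{e\in\fh_x:\ e\text{ is nilpotent and commutes with }\fa\}.
\end{equation}
If $x$ is distinguished, only $\fa=0$ occurs and the sum is $\#\fh_x$.

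In general let $\cH_x$ have rank $l$ and Cartan subgroups of dimension $l'$. The connected centralizer of $\fa$ in $\cH_x$ has the same $l$ and $l'$. Its maximal tori are the maximal tori $\cT'$ of $\cH_x$ with $\fa\subseteq\Lie\cT'$. If its dimension is $n$, then it has $q^{n-l}$ unipotent elements and $q^{n-l'}$ maximal tori. Both counts follow from Steinberg's theorems~\cite{Steinberg} by lifting through the unipotent radical. Thus~\eqref{e_av} equals
$$q^{l'-l}\sum_{\cT'\subseteq\cH_x}\ \sum_{\fa\subseteq\Lie\cT'}\kappa(\fa).$$
Embed $\cT'$ in a maximal torus of $\cG^\circ$. As $q$ is large, the Lie algebra of that torus has a rational generic element $\xi$. The last sum is then $\sum_{s\in\Lie\cT'}\psi(\tr s\xi)$, which is zero for $\cT'\neq1$. The claim follows.

Now average~\eqref{e_N} over all of $\Omega$. Since $\#\cG=[\Omega:\Omega^\circ]\,\#\cG^\circ$, the result is
$$q^{d+\nu}\sum_M\frac{\#(\Aut M)^\circ}{\#\Aut M},$$
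where $M$ runs over the $\FF_q$-isometry classes of distinguished representations. An $F$-fixed distinguished class over $\FF$ consists of some number $j$ of $F$-orbits in $\cN^+$. It has $2^j$ forms over $\FF_q$, and each of them contributes $2^{-j}$. So the sum is $C_\al(q)$.
\end{proof}

Let $H^j_{\sgn}$ be the $\sgn$-isotypic part of $H^j$. For large $n$ and every $w$ the set $\ft^\circ$ contains an element fixed by $wF^n$. Lemmas~\ref{l_pure} and~\ref{l_count} give
$$C_\al(q^n)=q^{n(d+\nu)}\sum_j(-1)^j\tr\big(F^{-n},H^j_{\sgn}\big)$$
for all large $n$. Eigenvalues for different $j$ have different absolute values, so they cannot cancel. The left hand side is a polynomial in $q^n$. It follows that $H^j_{\sgn}=0$ for odd $j$ and
$$C_\al(q)=\sum_j\dim H^{2j}_{\sgn}\cdot q^{d+\nu-j}.$$
This proves Theorem~\ref{t_pos}.

\section{Examples}\label{s_ex}

\begin{prop}
Let $n>0$, let $u_1,u_2,u_3\in\NN$, and put $f=n^2+2\sum u_j^2-2n\sum u_j$. An $n$-dimensional orthogonal space over $K$ has an orthogonally indecomposable triple of subspaces of dimensions $u_1,u_2,u_3$ if and only if $f\leq2$. If $f$ is $1$ or $2$, the triple is unique up to isometry.
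\end{prop}
\begin{proof}
Take an orthogonal vertex $0$ and arrows $j\to0\to\si j$ for $j=1,2,3$. The kernel of a mapping $M_j\to M_0$ splits off, so indecomposables with $n>0$ are triples of subspaces. We have $f=\frac12(\al,\al)$, and $f$ takes the values $1,2,2,2$ on the simple roots. The Cartan matrix is hyperbolic.

By \cite[Proposition 5.10]{KacBook}, the imaginary roots are the non-zero vectors with $f\leq0$. The real roots are the vectors such that $f>0$ and $f$ divides $n$ and all $2u_j$. The divisibility implies that $f^2$ divides $2f$, so $f\leq2$. Conversely, it holds for $f=1$, and it holds for $f=2$ because $f\equiv n\pmod 2$. Now apply Theorem~\ref{t_main}.
\end{proof}

Finally, consider one orthogonal vertex with two symmetric loops, that is, pairs of symmetric $n\times n$ matrices under $O(n)$. Here $A_1=B_1=S_1=q^2$, and Lemma~\ref{l_hua} gives $P_2=q^5/(1-q^{-2})$. From~\eqref{e_E}, \eqref{e_C} and~\eqref{e_P} we obtain
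$$C_2=q^5+q^3,\qquad E_2=S_2=q^5-q^4+q^3+q^2 .$$

The second formula can be checked directly. The traces of the two matrices contribute a factor $q^2$. In an indecomposable pair the traceless parts are either linearly independent or non-trivially span a line of nilpotent matrices. Pairs of the first kind are classified by their non-degenerate Gram matrices, of which there are $q^3-q^2$. Pairs of the second kind are classified by the $q+1$ points of a projective line.

Thus $E_\al$ and $S_\al$ can have negative coefficients, and neither can replace $C_\al$ in Theorem~\ref{t_pos}.

\end{document}
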